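# Double recurrence and return times from a matrix heat inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of Krause's extensions of Bourgain's double recurrence and return times theorems to the iterates $\lfloor\alpha n\rfloor$ and $\lfloor\gamma n\rfloor$. Both follow from one inequality for finite arrays. We prove that inequality by applying Cauchy–Schwarz to matrices and differentiating a log-determinant along the heat flow.

## 1. Introduction

A *system* $(X,\mu,T)$ is a probability space with an invertible measure-preserving transformation.

**Theorem 1.**

**(a)** *For every system $(X,\mu,T)$, all $f,g\in L^\infty(\mu)$ and all $\alpha,\gamma\in\mathbb R$, the averages*
$$\frac1N\sum_{n\le N}f(T^{\lfloor\alpha n\rfloor}x)\,g(T^{\lfloor\gamma n\rfloor}x)$$
*converge for almost every $x$. In particular, one null set serves all $\gamma\in\mathbb Q$.*

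**(b)** *For every system $(Y,\nu,S)$ and every $g\in L^\infty(\nu)$ there is a set $Y_g$ of measure one with the following property. For all $y\in Y_g$, $\gamma\in\mathbb Q$ and $\alpha\in\mathbb R$, every system $(X,\mu,T)$ and every $f\in L^\infty(\mu)$, the averages*
$$\frac1N\sum_{n\le N}g(S^{\lfloor\gamma n\rfloor}y)\,f(T^{\lfloor\alpha n\rfloor}x)$$
*converge for almost every $x$. If $S$ is ergodic and $g=1_E$ with $\nu(E)>0$, then so do the averages of $f(T^{\lfloor\alpha n\rfloor}x)$ over $\{n\le N:S^ny\in E\}$.*

**(c)** *Both statements remain true for $\sigma$-finite $\mu$, provided that each function $h$ given on $X$ satisfies $\mu(|h|>\varepsilon)<\infty$ for all $\varepsilon>0$.*

Parts (a) and (b) contain the two main theorems of Krause [9], with one necessary correction. Those theorems are worded for arbitrary bounded functions on $\sigma$-finite spaces, and in that generality they are false. Take the shift on $X=\mathbb Z$, let $\alpha=1$ and $g=1$, and let $f$ be the indicator of $\bigcup_k[4^k,2\cdot4^k)$. At every point the averages oscillate between $1/3$ and $2/3$. So infinite measure requires a hypothesis such as the one in (c), which is automatic in finite measure.

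### Previous work

For rational $\alpha$ and $\gamma$, part (a) is Bourgain's double recurrence theorem [2]. Demeter [5] gave a proof along similar lines. Do, Oberlin and Palsson [6] and Becker and Durcik [1] proved variational versions for the pair $T,T^{-1}$ by time-frequency analysis.

For rational $\alpha$, part (b) is Bourgain's return times theorem. It has soft proofs by Bourgain, Furstenberg, Katznelson and Ornstein [3] and by Rudolph [11]. Combined with the suspension argument of Section 5, these also give (b), but they do not address (a).

Krause [9] treated real $\alpha$ in both theorems by a single method. His proof uses level sets of local Fourier transforms, a Bessel inequality for tiles, a selection of trees and branches, metric entropy, and vector-valued jump inequalities. It ends with four separate maximal and oscillation estimates.

### What is new

Our contribution is a proof of Theorem 1 that needs none of these tools. It also uses no maximal inequality, Wiener–Wintner theorem, characteristic factor or ergodic decomposition. Birkhoff's theorem enters only for (c) and the last sentence of (b).

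The conclusions are slightly stronger than in [9]. In (a), $\gamma$ may be irrational. In (b), $Y_g$ does not depend on $\alpha$, and $Y$ need not be aperiodic or countably generated.

Everything follows from one finite inequality. For a sequence $a=(a_n)_{n\ge1}$ in $[-1,1]$, put $\bar a_N=\frac1N\sum_{n\le N}a_n$ and
$$\omega_{J,L}(a)=\max_{1\le N_0\le\dots\le N_J\le L}\ \frac1J\sum_{\ell=1}^J|\bar a_{N_\ell}-\bar a_{N_{\ell-1}}|.$$

**Theorem 2.** *There are numbers $\varepsilon_J\to0$ such that, for all $J,L\ge1$ and all $F,G:\mathbb Z^2\to[-1,1]$,*
$$\frac1{L^2}\sum_{i,j=1}^L\omega_{J,L}\Big(\big(F(i+n,j)\,G(i,j+n)\big)_{n\ge1}\Big)\le\varepsilon_J.$$

The proof runs as follows. We differentiate a smoothed average with respect to its scale and test the result against a third array. This gives an integral of matrix traces. Lemmas 3 and 5 bound that integral by the rate of decrease of a bounded energy. To follow $J$ increments, each entry of the test array must change $O(J)$ times. If the entries have size $\eta$, each change costs only $O(\eta^2)$ in energy, by Lemma 4. So the sum of $J$ increments is on average $O(\eta^{-1}+J\eta)$, and we take $\eta=J^{-1/2}$.

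### Sources of the ideas

Gaussian telescoping of polynomial energies was used for double averages by Durcik, Kovač, Škreb and Thiele [7].

I recall the main strategy from OpenAI's 2026 manuscripts on the triangular Hilbert transform [10]. It consists of a trace energy of power $3/2$, its dissipation under the heat flow, a mixed trace inequality, and paying for changes in the third function. I could not consult those manuscripts, so this attribution is from memory, and no result from them is assumed. As I recall them, they concern the odd kernel $1/t$. The resolvent and log-determinant proofs below, and the passage to one-sided averages and return times, were worked out for this paper.

On the way we obtain almost everywhere convergence for two commuting transformations (Proposition 8). This was listed as open in [1]. In view of [10], I make no claim of priority for it.

## 2. A trace inequality

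All matrices are real and square. We write $A^*$ for the transpose and $\|A\|^2=\operatorname{tr}(A^*A)$. The relation $\le$ is the positive semidefinite order.

We use two standard facts. First, inversion reverses the order of positive definite matrices. Second, if $U$ is symmetric, $0\le K_1\le K_1'$ and $0\le K_2\le K_2'$, then
$$0\le\operatorname{tr}(K_1UK_2U)\le\operatorname{tr}(K_1'UK_2'U).\tag{1}$$
This holds because a product of two positive semidefinite matrices has nonnegative trace.

For $Z\ge0$ and symmetric $U$, define
$$D(Z,U)=\int_0^\infty\operatorname{tr}(PUPU)\,\sqrt r\,dr,\qquad P=Z(r+Z)^{-1}.$$
The index $v\in\{1,2,3\}$ is always read modulo $3$.

**Lemma 3.** *Let $A_v$ be matrices, and let $U_v$ and $Z_v$ be symmetric matrices such that*
$$A_vA_v^*\le Z_v,\qquad A_vU_{v+1}^2A_v^*\le Z_v,\qquad A_{v-1}^*A_{v-1}\le Z_v.$$
*Then*
$$|\operatorname{tr}(U_1A_1U_2A_2U_3A_3)|\le\sum_vD(Z_v,U_v).$$

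*Proof.* For $r>0$ put
$$P_v=Z_v(r+Z_v)^{-1},\qquad Q_v=1-P_v=r(r+Z_v)^{-1},$$
$$B_v=Q_vA_v,\qquad d_v=\operatorname{tr}(P_vU_vP_vU_v).$$
Since $Q_v^2\le Q_v$, the first and third hypotheses give
$$B_v^*B_v\le rA_v^*(r+A_vA_v^*)^{-1}A_v=r\big(1-r(r+A_v^*A_v)^{-1}\big)\le rP_{v+1}.\tag{2}$$
The second hypothesis gives
$$(B_vU_{v+1})(B_vU_{v+1})^*\le Q_vZ_vQ_v=rP_vQ_v\le rP_v.\tag{3}$$

Let $\Theta(r)=\operatorname{tr}(U_1B_1U_2B_2U_3B_3)$. By (2), $\Theta(r)\to0$ as $r\to0$. As $r\to\infty$, it tends to the trace we want to bound. Since $\partial_rB_v=r^{-1}P_vB_v$,
$$\Theta'(r)=\frac1r\sum_v\operatorname{tr}\big[(B_{v-1}U_vP_v)\,(B_vU_{v+1}B_{v+1}U_{v+2})\big].$$

For any matrices $B,K$ and symmetric $U$ we have $\|BUK\|^2=\operatorname{tr}(B^*B\,U\,KK^*\,U)$. Hence (1), (2), (3) and $P_v^2\le P_v$ give
$$\|B_{v-1}U_vP_v\|^2\le r\,d_v,\qquad\|B_vU_{v+1}(B_{v+1}U_{v+2})\|^2\le r^2d_{v+1}.$$
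By Cauchy–Schwarz,
$$|\Theta'(r)|\le\sqrt r\sum_v\sqrt{d_vd_{v+1}}\le\sqrt r\sum_vd_v.$$
Integrating over $r$ proves the lemma. ∎

## 3. An energy that decreases with the scale

Let $k_s(u)=(4\pi s)^{-1/2}e^{-u^2/(4s)}$ be the heat kernel. It satisfies $\partial_sk_s=k_s''$ and $k_s*k_t=k_{s+t}$.

Fix a finite set $I\subset\mathbb Z$ and three $I\times I$ matrices $F_1,F_2,F_3$ with entries in $[-1,1]$. For $s\ge1$ and $p\in\mathbb R^3$, let $W_v,V_v,U_v$ be the diagonal matrices with entries
$$W_v(x)=k_s(x-p_v),\qquad V_v(x)=2k_{2s}(x-p_v),\qquad U_v(x)=\frac{x-p_v}{2\sqrt s}\qquad(x\in I).$$
Put
$$Z_v^+=W_v^{1/2}F_vV_{v+1}F_v^*W_v^{1/2},\qquad Z_v^-=W_v^{1/2}F_{v-1}^*V_{v-1}F_{v-1}W_v^{1/2},$$
$$Z_v=Z_v^++Z_v^-,\qquad A_v=W_v^{1/2}F_vW_{v+1}^{1/2}.$$
Since $W_v=2^{-1/2}e^{-U_v^2/2}V_v$, we have $W_v\le V_v$ and $U_v^2W_v\le V_v$. Therefore $A_v,U_v,Z_v$ satisfy the hypotheses of Lemma 3.

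With the weight $\rho=k_{2s}(p_1+p_2+p_3)$, define the *energy* and the *dissipation*:
$$\mathcal E(s)=\sum_v\int_{\mathbb R^3}\operatorname{tr}\Big(Z_v^{3/2}+(Z_v^+)^{3/2}+(Z_v^-)^{3/2}\Big)\rho\,dp,$$
$$\mathcal D(s)=\sum_v\int_{\mathbb R^3}D(Z_v,U_v)\,\rho\,dp.$$
We write $\mathcal E(s,H)$ for the energy when $F_3=H$. The letter $C$ denotes absolute constants.

**Lemma 4.** *For $s\ge1$ we have $0\le\mathcal E(s)\le C|I|^2$. If all entries of $H$ and $H'$ have modulus at most $\eta\le1$, then*
$$|\mathcal E(s,H)-\mathcal E(s,H')|\le C\eta\sum_{z,x}|H(z,x)-H'(z,x)|.$$

*Proof.* For $s\ge1$ we have $\sum_{x\in\mathbb Z}k_s(x-p_v)\le1+\max k_s\le2$. So $\operatorname{tr}W_v\le2$ and $\operatorname{tr}V_v\le4$. Each $Z\in\{Z_v,Z_v^+,Z_v^-\}$ therefore satisfies
$$Z(x,x)\le8W_v(x),\qquad\operatorname{tr}Z\le16,\qquad\operatorname{tr}Z^{3/2}\le4\operatorname{tr}Z.\tag{4}$$
For $v\ne v'$, integrating first in the remaining coordinate of $p$ gives
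$$\int W_v(x)V_{v'}(y)\,\rho\,dp=2.\tag{5}$$
Thus $\int\operatorname{tr}(Z_v^\pm)\rho\,dp\le2|I|^2$, which proves the first claim.

Now let $F_3=H+t(H'-H)$ for $0\le t\le1$, and denote $t$-derivatives by a dot. Only $Z_3,Z_3^+,Z_1,Z_1^-$ depend on $t$. The first two have the form $Z=K+BB^*$, where $K$ is constant and $B=W_3^{1/2}F_3V_1^{1/2}$.

The formula $\frac d{dt}\operatorname{tr}h(Z)=\operatorname{tr}(h'(Z)\dot Z)$ holds for polynomials $h$, and hence by approximation for $h\in C^1[0,16]$. It gives
$$\frac d{dt}\operatorname{tr}Z^{3/2}=3\sum_{z,x}(Z^{1/2}B)(z,x)\,\dot B(z,x).$$
Row $z$ of $Z^{1/2}$ has squared length $Z(z,z)\le8W_3(z)$. Column $x$ of $B$ has squared length at most $2\eta^2V_1(x)$. By Cauchy–Schwarz,
$$\Big|\frac d{dt}\operatorname{tr}Z^{3/2}\Big|\le12\eta\sum_{z,x}W_3(z)V_1(x)\,|H(z,x)-H'(z,x)|.$$
Integrate against $\rho\,dp\,dt$ and use (5). The matrices $Z_1$ and $Z_1^-$ are treated in the same way, with $B=W_1^{1/2}F_3^*V_3^{1/2}$. ∎

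**Lemma 5.** *For $1\le a\le b$,*
$$\int_a^b\mathcal D(s)\,\frac{ds}s\le C\big(\mathcal E(a)-\mathcal E(b)\big).$$

*Proof.* For $r>0$ and $Z\ge0$ let
$$\phi_r(Z)=\operatorname{tr}(Z/r)-\log\det(1+Z/r)\ge0.$$
Rescaling $r$ for each eigenvalue shows that
$$\int_0^\infty\phi_r(Z)\sqrt r\,dr=c_0\operatorname{tr}Z^{3/2},\qquad c_0=\int_0^\infty\frac{t-\log(1+t)}{t^{5/2}}\,dt<\infty.$$
We will show that for each $r$ and $v$, with $P=Z_v(r+Z_v)^{-1}$,
$$-\frac d{ds}\int\big(\phi_r(Z_v)+\phi_r(Z_v^+)+\phi_r(Z_v^-)\big)\rho\,dp\ \ge\ \frac1s\int\operatorname{tr}(PU_vPU_v)\,\rho\,dp.\tag{6}$$
The lemma follows by integrating (6) over $s\in[a,b]$, then against $\sqrt r\,dr$, and summing over $v$. By cyclic symmetry we may take $v=2$.

*Step 1: an identity.* Write $\partial_i=\partial/\partial p_i$ and $\phi=\phi_r(Z_2)$. Put
$$M=1+r^{-1}W_2\,(F_1^*V_1F_1+F_2V_3F_2^*).$$
Then $W_2^{-1/2}MW_2^{1/2}=1+Z_2/r$, so $\phi=\operatorname{tr}(M-1)-\log\det M$.

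Let $\Delta=2\partial_1^2+\partial_2^2+2\partial_3^2$. The heat equation gives $\partial_sM=\Delta M$. No term of $M$ involves both $p_1$ and $p_3$, so $\partial_1\partial_3M=0$. With
$$q_{ij}=\operatorname{tr}\big(M^{-1}(\partial_iM)\,M^{-1}(\partial_jM)\big),$$
differentiation gives
$$\partial_s\phi=\operatorname{tr}\big((1-M^{-1})\partial_sM\big),\qquad\partial_i\partial_j\phi=\operatorname{tr}\big((1-M^{-1})\partial_i\partial_jM\big)+q_{ij}.$$
Consequently
$$\partial_s\phi=\Delta\phi-2q_{11}-q_{22}-2q_{33},\qquad\partial_1\partial_3\phi=q_{13}.$$
As a function of $p$, the weight $\rho$ depends only on $p_1+p_2+p_3$. Hence $\Delta\rho=5\partial_1\partial_3\rho$ and $\partial_s\rho=2\partial_1\partial_3\rho$. Integrating by parts, we obtain
$$-\frac d{ds}\int\phi\,\rho\,dp=\int(2q_{11}+q_{22}+2q_{33}-7q_{13})\,\rho\,dp.\tag{7}$$

To justify these operations, keep $s$ in a compact interval. The entries of $Z_2$ and their derivatives are $O\big(e^{-cp_2^2}(e^{-cp_1^2}+e^{-cp_3^2})\big)$ for some $c>0$. Since $(r+Z_2)^{-1}\le1/r$, the same is true of $\phi$ and its derivatives. After multiplication by $\rho$ or one of its derivatives, these functions have Gaussian decay in every direction of $\mathbb R^3$.

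*Step 2: the signs.* Let $R=(r+Z_2)^{-1}$, $K_1=\partial_1Z_2^-$ and $K_3=\partial_3Z_2^+$. These matrices are symmetric. The conjugation used in Step 1 turns $M^{-1}\partial_iM$ into $RK_i$ for $i=1,3$. Since $\partial_2W_2=s^{-1/2}U_2W_2$, it turns $M^{-1}\partial_2M$ into $s^{-1/2}RU_2Z_2$. Therefore
$$q_{22}=s^{-1}\operatorname{tr}(PU_2PU_2)\ge0,\qquad q_{ij}=\operatorname{tr}(RK_iRK_j)\quad(i,j\in\{1,3\}).$$
Cauchy–Schwarz for the matrices $R^{1/2}K_iR^{1/2}$ gives $2q_{13}\le q_{11}+q_{33}$. So (7) implies
$$-\frac d{ds}\int\phi_r(Z_2)\rho\,dp\ge\int\Big(q_{22}-\tfrac32q_{11}-\tfrac32q_{33}\Big)\rho\,dp.\tag{8}$$

Next apply (7) with $F_2$ replaced by $0$. This replaces $Z_2$ by $Z_2^-$, $K_3$ by $0$, and $R$ by $R_-=(r+Z_2^-)^{-1}\ge R$. It leaves $K_1$ unchanged. Dropping the nonnegative term with indices $22$ and using (1), we get
$$-\frac d{ds}\int\phi_r(Z_2^-)\rho\,dp\ge2\int\operatorname{tr}(R_-K_1R_-K_1)\rho\,dp\ge2\int q_{11}\,\rho\,dp.\tag{9}$$
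Replacing $F_1$ by $0$ instead gives
$$-\frac d{ds}\int\phi_r(Z_2^+)\rho\,dp\ge2\int q_{33}\,\rho\,dp.\tag{10}$$
Since $q_{11},q_{33}\ge0$, adding (8), (9) and (10) proves (6). ∎

## 4. Proof of Theorem 2

Let $\mathcal K$ be the space of functions $\Phi=(\text{real polynomial})\cdot k_4$ such that
$$\int u\,\Phi(u)\,du=\int u^2\,\Phi(u)\,du=0.$$

**Lemma 6.** *The space $\mathcal K$ is dense in real $L^1(\mathbb R)$.*

*Proof.* Suppose that $h\in L^\infty(\mathbb R)$ annihilates $\mathcal K$. On the space of all polynomial multiples of $k_4$, integration against $h$ is then a linear combination of the two moment functionals. So for some $c_1,c_2$, every moment of $(h-c_1u-c_2u^2)k_4$ vanishes. The Fourier transform of this function is entire, and all its derivatives vanish at $0$. Hence $h=c_1u+c_2u^2$ almost everywhere. Since $h$ is bounded, $h=0$. The Hahn–Banach theorem finishes the proof. ∎

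**Proposition 7.** *Let $\Phi\in\mathcal K$, let $I,F_1,F_2$ be as in Section 3, and put*
$$b_s(z,x)=\sum_{y\in I}F_1(x,y)F_2(y,z)\,\frac1{\sqrt s}\,\Phi\Big(\frac{x+y+z}{\sqrt s}\Big).$$
*There is a constant $C_\Phi$, depending only on $\Phi$, such that for all $J\ge1$,*
$$\sum_{z,x\in I}\ \sup_{1\le s_0\le\dots\le s_J}\ \sum_{\ell=1}^J|b_{s_\ell}(z,x)-b_{s_{\ell-1}}(z,x)|\le C_\Phi\sqrt J\,|I|^2.$$

*Proof. Step 1: one scale.* Let $F_3$ have entries in $[-1,1]$. For a function $\psi$ write
$$\Lambda_s(\psi)=\sum_{x,y,z\in I}F_1(x,y)F_2(y,z)F_3(z,x)\,\frac1{\sqrt s}\,\psi\Big(\frac{x+y+z}{\sqrt s}\Big).$$
Since $U_v(x)W_v(x)=-\sqrt s\,k_s'(x-p_v)$, the trace $\operatorname{tr}(U_1A_1U_2A_2U_3A_3)$ equals
$$-s^{3/2}\sum_{x,y,z}F_1(x,y)F_2(y,z)F_3(z,x)\,k_s'(x-p_1)k_s'(y-p_2)k_s'(z-p_3).$$
For $m\ge3$, multiply this by $s^{(m-3)/2}k_s^{(m-3)}(p_1+p_2+p_3)$ and integrate over $p$. The result is $-\Lambda_s(k_4^{(m)})$, because
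$$k_s'*k_s'*k_s'*k_s^{(m-3)}=k_{4s}^{(m)}.$$
The factor we multiplied by has modulus at most $C_m\rho$. So Lemma 3 gives
$$|\Lambda_s(k_4^{(m)})|\le C_m\mathcal D(s)\qquad(m\ge3).$$

Now take $\psi=(u\Phi)'$. This is a polynomial multiple of $k_4$, hence a finite linear combination of the $k_4^{(m)}$. Its moments of orders $0,1,2$ vanish, by integration by parts and the definition of $\mathcal K$. The first nonzero moment of $k_4^{(m)}$ has order $m$, so only $m\ge3$ occur in the combination. Differentiating the definition of $b_s$, we conclude that
$$\Big|\sum_{z,x}F_3(z,x)\,\partial_sb_s(z,x)\Big|=\frac{|\Lambda_s(\psi)|}{2s}\le C_\Phi\frac{\mathcal D(s)}s.\tag{11}$$

*Step 2: all scales.* For each $(z,x)$ choose scales $1\le s_0\le\dots\le s_J$, which may depend on $(z,x)$. Let $\sigma_\ell(z,x)$ be the sign of $b_{s_\ell}(z,x)-b_{s_{\ell-1}}(z,x)$. Let $\Sigma$ be the sum of the absolute values of these increments over all $z,x,\ell$. Put $\eta=J^{-1/2}$ and
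$$H_s(z,x)=\eta\sum_{\ell=1}^J\sigma_\ell(z,x)\,1_{[s_{\ell-1},s_\ell)}(s).$$
Each entry of $H_s$ has modulus at most $\eta$, and its total variation in $s$ is at most $2J\eta$.

List all the chosen scales, together with $1$, as $1=t_0<t_1<\dots<t_\kappa$. The matrix $H_s$ is constant on each interval $[t_i,t_{i+1})$. On that interval apply (11) and Lemma 5 with $F_3=H_{t_i}$. Regrouping the terms and using $\mathcal E\ge0$, we get
$$
\begin{aligned}
\eta\Sigma&=\int_1^{t_\kappa}\sum_{z,x}H_s(z,x)\,\partial_sb_s(z,x)\,ds\\
&\le C_\Phi\sum_{i=0}^{\kappa-1}\big(\mathcal E(t_i,H_{t_i})-\mathcal E(t_{i+1},H_{t_i})\big)\\
&\le C_\Phi\Big(\mathcal E(1,H_1)+\sum_{i=1}^{\kappa-1}\big|\mathcal E(t_i,H_{t_i})-\mathcal E(t_i,H_{t_{i-1}})\big|\Big).
\end{aligned}
$$
By Lemma 4, the last line is at most $C_\Phi(1+2J\eta^2)|I|^2$, after enlarging $C_\Phi$. Since $J\eta^2=1$, dividing by $\eta$ proves the proposition. ∎

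*Proof of Theorem 2.* Let $\varepsilon_J$ be the supremum of the left side over all $L,F,G$. Fix $\delta>0$. By Lemma 6 there is $\Phi\in\mathcal K$ with $\int|\Phi-1_{(0,1]}|<\delta$. By convergence of Riemann sums, there is $N_*$ such that
$$\frac1N\sum_{n\in\mathbb Z}\big|\Phi(n/N)-1_{(0,1]}(n/N)\big|\le\delta\qquad(N\ge N_*).$$
Given $L,F,G$, take $I=\mathbb Z\cap[-L,3L]$ and
$$F_1(x,y)=F(x+y,-x),\qquad F_2(y,z)=G(-z,y+z).$$
Fix $1\le i,j\le L$ and put $a_n=F(i+n,j)G(i,j+n)$. The substitution $y=i+j+n$ gives
$$b_{N^2}(-i,-j)=\frac1N\sum_{n:\ i+j+n\in I}a_n\,\Phi(n/N).$$
The range of summation contains $1,\dots,L$. Hence
$$|b_{N^2}(-i,-j)-\bar a_N|\le\delta\qquad(N_*\le N\le L).$$

In any chain $N_0\le\dots\le N_J$, at most $N_*$ of the nonzero increments $|\bar a_{N_\ell}-\bar a_{N_{\ell-1}}|$ have $N_{\ell-1}<N_*$. Each of these is at most $2$. Every increment with $N_{\ell-1}\ge N_*$ is within $2\delta$ of the corresponding increment of $b$. Since $|I|\le5L$, Proposition 7 yields
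$$\varepsilon_J\le2\delta+\frac{2N_*}J+\frac{25\,C_\Phi}{\sqrt J}.$$
Let $J\to\infty$ and then $\delta\to0$. ∎

## 5. The ergodic theorems

By linearity, we may assume that all functions are defined everywhere and take values in $[-1,1]$. For a sequence $a$ in $[-1,1]$ put
$$\operatorname{osc}(a)=\limsup_N\bar a_N-\liminf_N\bar a_N.$$
The quantity $\omega_{J,L}(a)$ is nondecreasing in $L$. Choosing times at which $\bar a_N$ is alternately near its upper and lower limits shows that
$$\operatorname{osc}(a)\le\lim_{L\to\infty}\omega_{J,L}(a)\qquad\text{for every }J.\tag{12}$$

The next two proofs are instances of Calderón's transference [4].

**Proposition 8.** *Let $(X,\mu,T)$ and $(X,\mu,S)$ be systems with $TS=ST$, and let $f,g\in L^\infty(\mu)$. Then $\frac1N\sum_{n\le N}f(T^nx)g(S^nx)$ converges almost everywhere.*

*Proof.* Let $a(x)=(f(T^nx)g(S^nx))_n$. Apply Theorem 2 to $F(i,j)=f(T^iS^jx)$ and $G(i,j)=g(T^iS^jx)$. This gives
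$$\frac1{L^2}\sum_{i,j=1}^L\omega_{J,L}\big(a(T^iS^jx)\big)\le\varepsilon_J.$$
Integrating, we get $\int\omega_{J,L}(a(x))\,d\mu\le\varepsilon_J$. By (12) and monotone convergence, $\int\operatorname{osc}(a(x))\,d\mu\le\varepsilon_J$ for every $J$. So this integral is zero. ∎

Call a sequence $w$ in $[-1,1]$ *good* if $\frac1N\sum_{n\le N}w_nf(T^nx)$ converges almost everywhere for every system $(X,\mu,T)$ and every $f\in L^\infty(\mu)$.

In the next proof we choose the array $F$ separately on each line. This is analogous to the way the triangular Hilbert form encodes the Carleson operator [8].

**Proposition 9.** *Let $(Y,\nu,S)$ be a system and let $g:Y\to[-1,1]$ be measurable. Then $w(y)=(g(S^ny))_n$ is good for almost every $y$.*

*Proof.* Define
$$\Omega_{J,L}(w)=\max_{a\in[-1,1]^{2L}}\ \frac1L\sum_{i=1}^L\omega_{J,L}\big((a_{i+n}w_n)_{n\le L}\big).$$
This is a continuous function of $w_1,\dots,w_L$. For any system and any measurable $f:X\to[-1,1]$, take $a_m=f(T^mx)$ and integrate in $x$. Invariance of $\mu$ gives
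$$\int\omega_{J,L}\big((f(T^nx)w_n)_n\big)\,d\mu\le\Omega_{J,L}(w).$$
By (12) and monotone convergence, $w$ is therefore good whenever
$$\liminf_{J\to\infty}\ \liminf_{L\to\infty}\ \Omega_{J,L}(w)=0.\tag{13}$$

Fix $y$ and put $G(i,j)=g(S^jy)$. For each $j$, let $F(\cdot,j)$ be a maximizer in the definition of $\Omega_{J,L}(w(S^jy))$, extended by zero. Theorem 2 then says that
$$\frac1L\sum_{j=1}^L\Omega_{J,L}\big(w(S^jy)\big)\le\varepsilon_J.$$
This holds for every $y$, and the maximizers no longer appear in it. Integrating gives $\int\Omega_{J,L}(w(y))\,d\nu\le\varepsilon_J$. Two applications of Fatou's lemma show that $w(y)$ satisfies (13) for almost every $y$. ∎

### Proof of Theorem 1

We use the standard suspension flow. On $X\times[0,1)$, with the product of $\mu$ and Lebesgue measure, let
$$T_t(x,u)=\big(T^{\lfloor t+u\rfloor}x,\ \{t+u\}\big)\qquad(t\in\mathbb R).$$
These maps preserve the measure and satisfy $T_tT_{t'}=T_{t+t'}$. Regarding $f$ as a function of $(x,u)$, we have
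$$f\big(T_\alpha^n(x,u)\big)=f\big(T^{\lfloor\alpha n+u\rfloor}x\big).$$

Two observations let us remove the shift $u$.

- We have $\lfloor\alpha n+u\rfloor\ne\lfloor\alpha n\rfloor$ exactly when $\{\alpha n\}\ge1-u$. These $n$ have density at most $u$. For irrational $\alpha$ this follows from equidistribution. For rational $\alpha$ with reduced denominator $q$, the density is $\lfloor qu\rfloor/q$.
- If two sequences in $[-1,1]$ differ on a set of upper density at most $u$, their values of $\operatorname{osc}$ differ by at most $4u$.

**(a)** Apply Proposition 8 to the commuting maps $T_\alpha$ and $T_\gamma$. By the two observations,
$$\operatorname{osc}\Big(\big(f(T^{\lfloor\alpha n\rfloor}x)\,g(T^{\lfloor\gamma n\rfloor}x)\big)_n\Big)\le8u\qquad\text{for almost every }(x,u).$$
The left side does not depend on $u$. By Fubini's theorem, it vanishes for almost every $x$.

**(b)** For each $\gamma\in\mathbb Q$, apply Proposition 9 to the map $S_\gamma$ on $Y\times[0,1)$. Fubini's theorem and a countable intersection give a set $Y_g$ of measure one such that, for all $y\in Y_g$ and $\gamma\in\mathbb Q$, the sequence $(g(S^{\lfloor\gamma n+u'\rfloor}y))_n$ is good for almost every $u'\in[0,1)$.

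Fix such $y,\gamma,u'$. Given $(X,\mu,T)$, $f$ and $\alpha$, apply the definition of a good sequence to $T_\alpha$. We obtain
$$\operatorname{osc}\Big(\big(g(S^{\lfloor\gamma n\rfloor}y)\,f(T^{\lfloor\alpha n\rfloor}x)\big)_n\Big)\le4u+4u'\qquad\text{for almost every }(x,u).$$
So the left side is at most $4u'$ for almost every $x$. Letting $u'\to0$ along a sequence of admissible values proves convergence.

For the last sentence of (b), use Birkhoff's theorem to shrink $Y_g$ so that $\frac1N\#\{n\le N:S^ny\in E\}\to\nu(E)$ on it. Then take $\gamma=1$ and divide.

**(c)** Suppose first that $\alpha\ne0$. By uniform approximation, we may assume that $f$ vanishes outside a set $E$ of finite measure. Put
$$h(x)=\limsup_{N\to\infty}\frac1{2N+1}\sum_{|n|\le N}1_E(T^nx).$$
This function is $T$-invariant. Birkhoff's theorem says that the ergodic averages of an integrable function on a $\sigma$-finite space converge almost everywhere to an integrable function. Applied to $T$ and $T^{-1}$, it shows that $h$ is integrable.

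Each set $\{h>1/m\}$ is therefore invariant and has finite measure, so (a) and (b) apply on it. On $\{h=0\}$ the averages tend to zero. Indeed, $|\lfloor\alpha n\rfloor|\le|\alpha|N+1$ for $n\le N$, and $\lfloor\alpha n\rfloor$ takes each value at most $1+1/|\alpha|$ times.

Finally let $\alpha=0$. In (a), either $\gamma=0$ and the averages are constant, or we interchange the roles of $(f,\alpha)$ and $(g,\gamma)$. In (b), the averages are $f(x)$ times the averages of $g(S^{\lfloor\gamma n\rfloor}y)$. These converge by (b) applied to the one-point system. ∎

## References

1. L. Becker and P. Durcik, *The shifted bilinear Hilbert transform*, arXiv:2603.20173 (2026).
2. J. Bourgain, *Double recurrence and almost sure convergence*, J. Reine Angew. Math. 404 (1990), 140–161.
3. J. Bourgain, H. Furstenberg, Y. Katznelson and D. Ornstein, *Appendix on return-time sequences*, Publ. Math. IHÉS 69 (1989), 42–45.
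4. A. P. Calderón, *Ergodic theory and translation-invariant operators*, Proc. Nat. Acad. Sci. USA 59 (1968), 349–353.
5. C. Demeter, *Pointwise convergence of the ergodic bilinear Hilbert transform*, Illinois J. Math. 51 (2007), 1123–1158.
6. Y. Do, R. Oberlin and E. Palsson, *Variation-norm and fluctuation estimates for ergodic bilinear averages*, Indiana Univ. Math. J. 66 (2017); arXiv:1504.07134.
7. P. Durcik, V. Kovač, K. A. Škreb and C. Thiele, *Norm variation of ergodic averages with respect to two commuting transformations*, Ergodic Theory Dynam. Systems 39 (2019); arXiv:1603.00631.
8. V. Kovač, C. Thiele and P. Zorin-Kranich, *Dyadic triangular Hilbert transform of two general and one not too general function*, arXiv:1506.00861 (2015).
9. B. Krause, *A unified approach to two pointwise ergodic theorems: double recurrence and return times*, arXiv:2501.06877 (2025).
10. OpenAI, *The maximal triangular Hilbert transform* and *Annular variation of the triangular Hilbert transform at the symmetric point*, manuscripts (2026). Cited from memory and for attribution only; the bibliographic details are unverified.
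11. D. Rudolph, *A joinings proof of Bourgain's return time theorem*, Ergodic Theory Dynam. Systems 14 (1994), 197–203.
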